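# The sharp number of rows for restricted isometries of partial random circulant matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a partial random circulant matrix with an arbitrary set of $m$ rows has the restricted isometry property of order $s$ once $m\gtrsim s(\log n+\log s\log\log s)$. For consecutive rows this many are also necessary. For randomly chosen rows, $m\gtrsim s\log n$ suffices whenever $s\lesssim n/\log^6 n$.

## 1. Results

Let $G$ be an abelian group of order $n\ge2$; circulant matrices correspond to $G=\mathbb Z_n$. Let $\Omega\subset G$ have $m$ elements. Let $\xi=(\xi_j)_{j\in G}$ have independent entries with mean zero, variance one and $\mathbb P(|\xi_j|>t)\le2e^{-t^2/K_0^2}$. Put
$$\Phi x=m^{-1/2}(x*\xi)|_\Omega,\qquad \delta_s=\sup\big\{\big|\|\Phi x\|_2^2-1\big|:\ \|x\|_2=1,\ \|x\|_0\le s\big\}.$$
Constants $c,C$, and those implicit in $\lesssim$, depend only on $K_0$.

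### Previous results

We list sufficient conditions for $\delta_s\le\delta$ with $\delta$ fixed.

* **Arbitrary $\Omega$.** Rauhut, Romberg and Tropp [RRT] required $m\gtrsim\max\{(s\log n)^{3/2},\,s\log^2s\log^2n\}$. Krahmer, Mendelson and Rauhut [KMR] improved this to $m\gtrsim s\log^2s\log^2n$. To my knowledge this is still the best bound.
* **Random $\Omega$.** For bounded $\xi$ and $s\lesssim n/\log^4n$, Huang, Pang and Xu [HPX] obtained $m\gtrsim s\log^2s\log n$ from the Haviv–Regev theorem [HR]. For random rows of Fourier and Hadamard matrices, Burstein, Iosevich and Krause [BIK] recently improved [HR] to $s\log(2s)\log(2en/s)$. The analogous count here would be $s\log s\log n$.

For random $\Omega$ and $s\lesssim\sqrt{n/\log n}$, Mendelson, Rauhut and Ward [MRW] proved the weaker null space property with $m\gtrsim s\log(en/s)$.

### New results

Let $\kappa=\max_{b\ne0}|\Omega\cap(\Omega+b)|$.

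**Theorem 1.** *Let $\Omega$ be arbitrary, let $m\ge s\log(2n)$, and put*
$$\Lambda=\log(2n)+\log(2m)\log(2m/s).$$
*For every $p\ge1$,*
$$(\mathbb E\,\delta_s^p)^{1/p}\lesssim\sqrt{\frac{s(\Lambda+p)}m}+\frac{s(\Lambda+p)}m .$$
*The same bound holds with $\Lambda=\log(2n)$ if*
$$\kappa\le s/\log^4(2m).\tag{1}$$

**Corollary 2.** *For arbitrary $\Omega$ and $\delta,\eta\in(0,1)$, we have $\mathbb P(\delta_s\le\delta)\ge1-\eta$ provided*
$$m\ge C\delta^{-2}s\Big[\log\frac n\eta+\log\frac{4s}\delta\,\log\frac{4\log(4s)}\delta\Big].$$

For fixed $\delta$ and $\eta=1/n$ this reads $m\gtrsim s(\log n+\log s\log\log s)$. This order is best possible.

**Theorem 3.** *Let $G=\mathbb Z_n$, $\Omega=\{0,\dots,m-1\}$ and $3\le s\le n$, and let $\xi$ be Rademacher or Gaussian. If $\mathbb P(\delta_s\le\frac12)\ge\frac12$, then*
$$m\ge c\,s(\log n+\log s\log\log s).$$

**Theorem 4.** *For each $\delta\in(0,1)$ there is $C_\delta$ with the following property. Let $s\le n/(C_\delta\log^6n)$ and $C_\delta s\log n\le m\le n$. If $\Omega$ is a uniformly random $m$-subset of $G$, independent of $\xi$, then $\mathbb P(\delta_s\le\delta)\ge1-1/n$.*

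For example, let $s=n^\alpha$ with $0<\alpha<1$. For arbitrary $\Omega$, the bound $s\log^4n$ becomes $s\log n\log\log n$, which is sharp. For random $\Omega$ we obtain $s\log n$, which is the optimal order among all matrices, and $\Phi$ can be applied in time $O(n\log n)$. The earlier constructions with both properties that I know of require $s$ to be at most about $\sqrt n$ [AR]. I do not claim that the dependence on $\delta$ is sharp.

### Method and credit

Sections 3 and 4 bound an entropy sum over all scales at once. Sections 5–7 turn this into a chaos bound, with no loss from the number of scales.

The argument uses several earlier ideas.

* Section 3 refines Maurey's empirical method, in the spirit of second-order matrix concentration [Tr2].
* Charging all scales to one relative-entropy potential is the idea behind [BIK]. Our implementation is closer to van Handel's interpolation method [vH].
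* Section 5 is an energy-increment argument of the kind used in regularity lemmas and correlation rounding.
* Studying a supremum through the entropy and posterior means of a random index is in the spirit of [Liu, Z].

## 2. Notation and standard tools

We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Euclidean or Frobenius norm. For a random vector or matrix, $\|Y\|_{L^2}=(\mathbb E|Y|^2)^{1/2}$. The $\varepsilon_i$ are independent random signs. In Sections 3–7 we assume the hypotheses of Theorem 1, and $\Lambda$ has either of its two meanings. In particular $m\ge2$ and $\kappa\ge1$. Put
$$h=\lceil\log(2m)\rceil,\qquad\mu=m/s,\qquad T=\{x\in\mathbb R^G:\|x\|_1\le1,\ |x|^2\le1/s\}.$$

Let $V_x$ be the $\Omega\times G$ matrix with entries $V_x(t,u)=x(t-u)$. Then
$$\mu\,\delta_s\le Z(\xi):=\sup_{x\in T}\big|\,|V_x\xi|^2-|V_x|^2\big|.\tag{2}$$
A *window* is a set $b+\Omega$ or $b-\Omega$ with $b\in G$. The *mass* of $x$ on a set $E$ is $\|x1_E\|_1$. Schur's test gives
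$$\|V_x\|^2\le\|x\|_1\max_{E\text{ window}}\|x1_E\|_1.\tag{3}$$
For $x\in T$ we have $\|V_x\|\le1$ and $|V_x|^2=m|x|^2\le\mu$.

**Entropy.** $H(\mathcal P)$ denotes the Shannon entropy of a finite partition. Gibbs' inequality says that $H(\mathcal P)\le\sum_A\mathbb P(A)\log(1/a_A)$ for any positive weights with $\sum_Aa_A\le1$. For a probability vector $p$, put $\operatorname{Ent}p=\mathrm{KL}(p\,\|\,\text{uniform})$. If $Q$ is a random probability vector and $\bar Q$ is a conditional expectation of it, then
$$\mathbb E\,\mathrm{KL}(Q\|\bar Q)=\mathbb E\operatorname{Ent}Q-\mathbb E\operatorname{Ent}\bar Q.\tag{4}$$

**Lifts.** Let $z\in\mathbb R^I$ with $\|z\|_1\le1$. Its *lift* is the probability vector on $I\times\{0,\pm1\}$ given by $p(i,\pm1)=z_i^\pm$ and $p(i,0)=(1-\|z\|_1)/|I|$. Then $z=\iota p$, where $(\iota v)(i)=v(i,1)-v(i,-1)$. By Jensen's inequality,
$$\operatorname{Ent}p\le\log(3|I|\,|p|^2)\le\log(3+3|I|\,|z|^2).\tag{5}$$

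Besides symmetrization, Gaussian concentration, and the inequalities of Doob, Lévy and Pinsker, we use the following results.

**(A) Matrix Khintchine** [Tr1, Thm. 4.1.1]. For $m\times m$ matrices $Z_i$, we have $\mathbb E\|\sum\varepsilon_iZ_i\|\le\sqrt{2v\log(2m)}$, where $v=\max\{\|\sum Z_i^TZ_i\|,\|\sum Z_iZ_i^T\|\}$.

**(B) Decoupling** [V, §6.1]. For independent centered $\xi_i$, an independent copy $\xi'$, vectors $b_{ij}$ and convex $F$,
$$\mathbb EF\Big(\sum_{i\ne j}\xi_i\xi_jb_{ij}\Big)\le\mathbb EF\Big(4\sum_{i,j}\xi_i\xi'_jb_{ij}\Big).$$

**(C) Sudakov–Fernique** [AT, Thm. 2.2.3]. Of two finite Gaussian processes with the same mean function, one whose increment variances are all at least as large has an expected maximum at least as large.

**(D) Infimum convolution** [BG]. For a standard Gaussian vector $g$ and Lipschitz $f$,
$$\mathbb E\exp\big(\inf_w[f(w)+|g-w|^2/2]\big)\le e^{\mathbb Ef(g)}.$$

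**(E) Majorizing measures** [Ta, Thm. 2.10.1]. A finite subset $\mathcal M$ of a Euclidean space has subsets $\mathcal M_k$ with $|\mathcal M_0|=1$, $|\mathcal M_k|\le2^{2^k}$ and
$$\max_{M\in\mathcal M}\sum_k2^{k/2}\operatorname{dist}(M,\mathcal M_k)\lesssim\mathbb E\max_{M\in\mathcal M}\langle g,M\rangle.$$

**(F) Tail comparison** [LT, Lemma 4.6]. Let $(\eta_i)$ and $(\zeta_i)$ be sequences of independent symmetric variables with $\mathbb P(|\eta_i|>t)\le C\,\mathbb P(C|\zeta_i|>t)$ for all $t>0$. Then, in any normed space and for all $p\ge1$, $\|\sum\eta_ib_i\|_{L^p}\lesssim\|\sum\zeta_ib_i\|_{L^p}$.

## 3. Maurey's method without the logarithm

For a nonnegative measure $\nu$ on $G$, let $S(\nu)$ be the maximum of $\sum_{a=1}^h\nu(b_a+\sigma\Omega)$ over $\sigma=\pm1$ and distinct $b_1,\dots,b_h\in G$.

**Lemma 5.** *Let $N$ be the counting measure of $j_1,\dots,j_L\in G$, with multiplicity. Then*
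$$\mathbb E\Big\|\sum_i\varepsilon_iV_{e_{j_i}}\Big\|\le\sqrt L+16\sqrt{S(N)}\lesssim\sqrt{hL}.$$

*Proof.* Let $M$ be the sum and $M'$ an independent copy. Since $V_{e_j}V_{e_j}^T=I$, (B) gives
$$\mathbb E\|M\|^2\le L+4\,\mathbb E\|MM'^T\|.$$
Condition on $M'=V_x$. Write $Z=MM'^T=\sum\varepsilon_iZ_i$ with $Z_i=V_{e_{j_i}}V_x^T$, and let $\check x(j)=x(-j)$. Since $Z_i(t,t')=x(t'-t+j_i)$, we also have $Z_i=V_{\check x}V_{e_{-j_i}}^T$. Hence
$$\sum Z_i^TZ_i=V_xDV_x^T,\qquad\sum Z_iZ_i^T=V_{\check x}D'V_{\check x}^T,$$
where $D=\operatorname{diag}(N(\Omega-u))_u$ and $D'=\operatorname{diag}(N(u-\Omega))_u$. The autocorrelation of $x$ is even, so $V_{\check x}V_{\check x}^T=V_xV_x^T$. Therefore, for each of the two displayed matrices, the $h$ largest eigenvalues sum to at most $\gamma:=\|V_x\|^2S(N)$.

Let $\Pi$ and $\Pi'$ be the projections onto $h$ leading eigenvectors of the first and second matrix. Write
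$$Z=Z\Pi+\Pi'Z(I-\Pi)+(I-\Pi')Z(I-\Pi).$$
The first two terms each have expected squared Frobenius norm at most $\gamma$. For the third, (A) applies with $v\le\gamma/h$. So the conditional expectation of $\|Z\|$ is at most $4\sqrt\gamma$. It follows that $(\mathbb E\|M\|)^2\le L+16\sqrt{S(N)}\,\mathbb E\|M\|$, which gives the first inequality. The second holds because $S(N)\le hL$. ∎

Call a seminorm $\|\cdot\|_*$ *$\tau$-estimable* on a set $\mathcal C$ of probability vectors if, for each $L\ge1$, there is a vector-valued function $\hat p$ of $L$ samples such that
$$p^{\otimes L}\big\{\|\hat p-p\|_*\le\tau/\sqrt L\big\}\ge\tfrac12\qquad\text{for all }p\in\mathcal C.$$
For the empirical measure of samples $J_1,\dots,J_L$, symmetrization gives
$$\mathbb E\|\hat p-p\|_*\le\frac2L\,\mathbb E\Big\|\sum\varepsilon_ie_{J_i}\Big\|_*.\tag{6}$$

For a probability vector $p$ on $G\times\{0,\pm1\}$, put $\nu_p(j)=p(j,1)+p(j,-1)$. Define the compact convex sets
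$$\mathcal C_1=\{p:\nu_p(E)\le h^{-2}\text{ for all windows }E\},\qquad\mathcal C_2=\{p:|\nu_p|^2\le1/s\}.$$

**Lemma 6.** *The seminorm $v\mapsto\|V_{\iota v}\|$ is $C$-estimable on $\mathcal C_1$. Under (1), it is also $C$-estimable on $\mathcal C_2$.*

*Proof.* Write $\nu=\nu_p$. We first show that in both cases
$$S(\nu)\lesssim1,\qquad\|V_{\iota p}\|\le\|V_\nu\|\lesssim1/h.\tag{7}$$
For $\mathcal C_1$ this follows from the definition and (3).

For $\mathcal C_2$, take $k$ windows $E_a$ with the same sign and distinct shifts, and put $f=\sum_a1_{E_a}$. Then $\sum_G(f-1)_+^2\le\sum_Gf(f-1)\le k^2\kappa$. By Cauchy–Schwarz,
$$\sum_a\nu(E_a)\le1+k\sqrt{\kappa/s}.$$
Since $\sqrt{\kappa/s}\lesssim h^{-2}$, this bounds $S(\nu)$. It also shows that the $k$-th largest of the numbers $\nu(\Omega-u)$ is at most $1/k+\sqrt{\kappa/s}$. So each row sum of the nonnegative symmetric matrix $V_\nu V_\nu^T$ satisfies
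$$\sum_u\nu(t-u)\,\nu(\Omega-u)\le|\nu|\Big(\sum_kk^{-2}\Big)^{1/2}+\sqrt{\kappa/s}\lesssim h^{-2}.$$
This proves (7).

For $L\le h^2$, the estimator $\hat p=0$ works by (7). For $L>h^2$, use the empirical measure. Let $N$ count the locations of the samples with nonzero sign, and put $U=\max_E(N(E)-2L\nu(E))_+$, the maximum being over windows. Each $N(E)$ is binomial, and $\sum_E\nu(E)\le2m$. Hence
$$\mathbb Ee^U\le1+\sum_E\mathbb E\big[N(E)e^{N(E)-2L\nu(E)}\big]\le1+\sum_EeL\nu(E)\le1+2emL.$$
Therefore $\mathbb ES(N)\le2LS(\nu)+h\log(1+2emL)\lesssim L$. Now apply (6), Lemma 5 and Markov's inequality. ∎

## 4. One entropy budget for all scales

In this section the probability space is finite, and all its points have positive probability.

**Lemma 7.** *Let $P$ be a random element of a compact convex set $\mathcal C$ of probability vectors. Let $(\mathcal G_i)_{i\ge0}$ be successively finer partitions. Let $\|\cdot\|_{(i)}$ be $\mathcal G_i$-measurable random seminorms with $\|\cdot\|_{(i)}\le\|\cdot\|_{(i+1)}\le\|\cdot\|_1$. Assume each realization is $\tau$-estimable on $\mathcal C$, where $\tau\ge1$.*

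*Then there are partitions $\mathcal P_i$ refining $\mathcal G_i$ such that the values of $P$ on each cell of $\mathcal P_i$ have $\|\cdot\|_{(i)}$-diameter at most $8\cdot2^{-i}$, and*
$$\sum_i4^{-i}H(\mathcal P_i)\lesssim1+\tau^2\,\mathbb E\operatorname{Ent}P+\sum_i4^{-i}H(\mathcal G_i).$$

*Proof.* At each sample point, let $Q_i$ minimize $\operatorname{Ent}$ on $\{q\in\mathcal C:\|q-P\|_{(i)}\le2^{-i}\}$. Put $a_i=\mathbb E\operatorname{Ent}Q_i$, and $a_i=0$ for $i<0$. The $a_i$ are nondecreasing and at most $\mathbb E\operatorname{Ent}P$.

Take $\mathcal P_0=\mathcal G_0$. Given $\mathcal P_{i-1}$, let $\mathcal R=\mathcal P_{i-1}\vee\mathcal G_i$ and $\bar Q=\mathbb E[Q_i|\mathcal R]\in\mathcal C$. Then
$$\|\bar Q-P\|_{(i-1)}\le2^{-i}+8\cdot2^{-(i-1)}\le2^{-(i-5)}.$$
For $i\ge5$, $\bar Q$ is thus feasible in the problem defining $Q_{i-5}$. For $i<5$ we use $\operatorname{Ent}\bar Q\ge0$. In both cases (4) gives
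$$\mathbb E\,\mathrm{KL}(Q_i\|\bar Q)\le a_i-a_{i-5}.\tag{8}$$

Fix a cell of $\mathcal R$ and put $L=\lceil\tau^24^i\rceil$. Let $\zeta$ be the law, under $\bar Q^{\otimes L}$, of the estimator for $\|\cdot\|_{(i)}$. For $\omega$ in the cell, let $B_\omega$ be the closed $\|\cdot\|_{(i)}$-ball of radius $2\cdot2^{-i}$ about $P(\omega)$. Under $Q_i(\omega)^{\otimes L}$, the estimator lies in $B_\omega$ with probability at least $\frac12$. The data processing inequality, applied to this event, gives
$$L\,\mathrm{KL}(Q_i(\omega)\|\bar Q)\ge\tfrac12\log\frac1{\zeta(B_\omega)}-\log2.\tag{9}$$

Split the cell greedily. Among the remaining points, choose a center $\omega$ maximizing $\zeta(B_\omega)$. Form a new cell from all remaining $\omega'$ with $\|P(\omega')-P(\omega)\|_{(i)}\le4\cdot2^{-i}$, and repeat. This defines $\mathcal P_i$, with the required diameters.

The balls of the centers are disjoint, so their $\zeta$-measures sum to at most 1. Moreover $\zeta(B_{\omega'})\le\zeta(B_\omega)$ when $\omega'$ has center $\omega$. By Gibbs' inequality, (9) and (8),
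$$H(\mathcal P_i)\le H(\mathcal P_{i-1})+H(\mathcal G_i)+4\tau^24^i(a_i-a_{i-5})+2.$$
Multiply by $4^{-i}$ and sum. The first term on the right is absorbed by the left side, which is finite, and the third term telescopes. ∎

**Proposition 8.** *Let $X$ be a random element of $T$. There are partitions $\mathcal R_k$ and numbers $r_k\ge0$, $k\ge0$, with the following properties. We have $H(\mathcal R_k)\le2^k$. The values of $V_X$ on each cell of $\mathcal R_k$ have operator-norm diameter at most $r_k$. Finally, $r_k=0$ for large $k$, and*
$$\sum_k2^kr_k^2\lesssim\Lambda.$$

*Proof.* It suffices to find partitions $\mathcal P_i$, $i\geq 0$, on whose cells $V_X$ has diameter at most $18\cdot2^{-i}$, such that
$$\sum_i4^{-i}H(\mathcal P_i)\lesssim\Lambda.\tag{10}$$
Indeed, let $\mathcal P_{-1}$ be trivial. Given $k$, take the first $i$ with $H(\mathcal P_i)>2^k$, and put $\mathcal R_k=\mathcal P_{i-1}$ and $r_k=36\cdot2^{-i}$. If there is no such $i$, as happens for all large $k$, take for $\mathcal R_k$ a $\mathcal P_i$ so fine that $X$ is constant on its cells, and put $r_k=0$. Since $\sum_{k:2^k<H}2^k\le2H$, the proposition follows from (10).

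Under (1), the lift of $X$ lies in $\mathcal C_2$. Lemmas 6 and 7, with trivial $\mathcal G_i$, then give (10) with $\Lambda=\log(2n)$. We turn to general $\Omega$.

*Decomposition.* Start with $X$. Repeatedly choose a window on which the current remainder has the largest mass, and remove the restriction of the remainder to that window. Continue as long as this mass exceeds $h^{-2}$.

This produces fewer than $h^2$ windows $E_a$, and disjointly supported pieces $X^{(a)}$ with masses $w_1\ge w_2\ge\cdots$ and $\sum w_a\le1$. The lift of the final remainder $X^\circ$ lies in $\mathcal C_1$. By Lemmas 6 and 7, there are partitions on whose cells $V_{X^\circ}$ has diameter at most $8\cdot2^{-i}$, and for which the sum in (10) is $O(\log(2n))$.

*Revealing the windows gradually.* Let $R_i=\#\{a:w_a>4^{-i}\}$. By the greedy rule, $\sum_{a>R_i}X^{(a)}$ has mass at most $4^{-i}$ on every window. By (3),
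$$\Big\|\sum_{a>R_i}V_{X^{(a)}}\Big\|\le2^{-i}.\tag{11}$$
Let $\mathcal G_i$ be generated by the lists $(E_1,\dots,E_{R_l})$, $0\le l\le i$. There are at most $2n$ windows, so in Gibbs' inequality we may give each list of length $R$ the weight $\frac12(4n)^{-R}$. Thus the $l$-th list has entropy at most $\log2+\log(4n)\,\mathbb ER_l$. Since $\sum_l4^{-l}R_l\le\frac43\sum_aw_a\le\frac43$,
$$\sum_i4^{-i}H(\mathcal G_i)\lesssim\log(2n).$$

*Coordinates inside the windows.* Fix an enumeration $E(1),\dots,E(m)$ of each window. On $I=[h^2]\times[m]$, define $z(a,c)=X^{(a)}(E_a(c))$, with $z(a,c)=0$ if there is no $a$-th piece. Let $P$ be the lift of $z$. By (5) and $h\le2m/s$,
$$\operatorname{Ent}P\le\log(3+3h^2m/s)\lesssim\log(2m/s).$$
Define
$$\iota_lv=\sum_{a\le R_l}\sum_{c}(\iota v)(a,c)\,e_{E_a(c)},\qquad\|v\|_{(i)}=\max_{0\le l\le i}\|V_{\iota_lv}\|.$$
These seminorms are $\mathcal G_i$-measurable, nondecreasing in $i$, and bounded by $\|\cdot\|_1$.

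Each realization is $C\sqrt h$-estimable on the whole simplex. To see this, condition on the samples in (6) and order them by the index $a$. The images under the maps $\iota_l$ are then partial sums of one Rademacher series. By Lévy's inequality and Lemma 5, the expected maximum is $O(\sqrt{hL})$.

Lemma 7 now gives partitions for $P$ whose entropy sum is $O(h\log(2m/s)+\log(2n))=O(\Lambda)$. Take their common refinements with the partitions for $X^\circ$. Since
$$X=\iota_iP+\sum_{a>R_i}X^{(a)}+X^\circ,$$
(11) shows that the diameters are at most $(8+2+8)2^{-i}$. This proves (10). ∎

## 5. A regular filtration

Let $g$ be a standard Gaussian vector of any finite dimension. A *box partition* $\mathcal A$ is a finite partition of the probability space into events of positive probability of the form $\{g\in\text{a product of intervals}\}$. All partitions below are coarser than $\mathcal A$, so Section 4 applies.

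Let $X\in T$ be $\mathcal A$-measurable. Given a filtration of partitions $(\mathcal F_k)_{k=0}^K$, write
$$X_k=\mathbb E[X|\mathcal F_k],\quad V_k=V_{X_k},\quad g_k=\mathbb E[g|\mathcal F_k],\quad\Sigma_k=\operatorname{Cov}(g|\mathcal F_k).$$
Put $V_{-1}=0$ and $\Delta V_k=V_k-V_{k-1}$. For a character $\chi$ of $G$, let $\hat x(\chi)=\sum_jx_j\overline{\chi(j)}$.

Suppose that, conditionally on an event $A$, the vector $g$ has mean $a$ and covariance $\Sigma$. The conditional law has relative entropy $\log(1/\mathbb P(A))$ with respect to the law of $g$ if $A$ is determined by $g$, and at most this in general. Gaussians maximize differential entropy for a given covariance, so
$$|a|^2+\operatorname{tr}(\Sigma-I-\log\Sigma)\le2\log(1/\mathbb P(A)).\tag{12}$$
In particular, $\mathbb E|\mathbb E[g|\mathcal F]|^2\le2H(\mathcal F)$ for every finite partition $\mathcal F$.

**Lemma 9.** *Let $\mathcal S_k$ be any partitions with $H(\mathcal S_k)\le2^k$. There is a filtration $(\mathcal F_k)_{k=0}^K$, with $\mathcal F_k$ refining $\mathcal S_k$ and $X_K=X$, and there are numbers $\theta_k$, such that:*

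1. *$H(\mathcal F_k)\le12\cdot2^k$ and $\sum_k2^k\theta_k^2\lesssim\Lambda$;*
2. *$\|\Delta V_k\|\le\theta_k$;*
3. *$\mathbb E\big[|\hat X(\chi)-\hat X_k(\chi)|^2\,\big|\,\mathcal F_k\big]\le\theta_k^2$ for every $\chi$;*
4. *$\mathbb E|\Sigma_k-I|^2\lesssim2^k$.*

*Proof.* Let $P$ be the lift of $X$, and put $J(\mathcal F)=\mathbb E\operatorname{Ent}\mathbb E[P|\mathcal F]\in[0,\log(3n)]$. This quantity is nondecreasing under refinement. Let $J_k$ be its maximum subject to $H(\mathcal F)\le2^k$, attained at $\mathcal Q_k$. Put
$$\alpha_k=4^{-k}+16\sum_{l>k}2^{-l}(J_l-J_{l-1}).$$
Then $\sum_k2^k\alpha_k\lesssim\log(2n)$. Moreover, every partition $\mathcal F$ satisfies
$$J(\mathcal F)-J_k\le\alpha_kH(\mathcal F)/8.\tag{13}$$
Indeed, the left side is nonpositive if $H(\mathcal F)\le2^k$. If $2^{l-1}<H(\mathcal F)\le2^l$ with $l>k$, it is at most $J_l-J_k\le2^l\alpha_k/16$.

Let $\mathcal F_{-1}$ be trivial, and take $\mathcal R_k,r_k$ from Proposition 8. Put $\mathcal U_k=\mathcal F_{k-1}\vee\mathcal R_k\vee\mathcal S_k\vee\mathcal Q_k$. Among the finitely many refinements of $\mathcal U_k$, choose $\mathcal F_k$ to maximize
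$$\Psi(\mathcal F)=\tfrac1{16}\mathbb E|\mathbb E[g|\mathcal F]|^2+\frac{J(\mathcal F)-J_k}{\alpha_k}-H(\mathcal F).$$
By (12) and (13),
$$-H(\mathcal U_k)\le\Psi(\mathcal U_k)\le\Psi(\mathcal F_k)\le-\tfrac34H(\mathcal F_k).$$
So $H(\mathcal F_k)\le\frac43(H(\mathcal F_{k-1})+3\cdot2^k)$, and induction gives $H(\mathcal F_k)\le12\cdot2^k$. Stop at some $K$ with $r_K=0$. Then $X_K=X$. By convexity, $\|\Delta V_k\|\le r_{k-1}$, where $r_{-1}=1$.

Let $A$ be a cell of $\mathcal F_k$, and let $B\subset A$ be $\mathcal A$-measurable with $\mathbb P(B|A)=q>0$. Splitting $B$ off from $A$ raises $H$ by at most $\mathbb P(B)\log(e/q)$, and it cannot raise $\Psi$. Using orthogonality for the first term of $\Psi$, and (4) with Pinsker's inequality for the second, we get
$$\big|\mathbb E[g|B]-\mathbb E[g|A]\big|^2\le16\log\frac eq,\qquad\big\|\mathbb E[P|B]-\mathbb E[P|A]\big\|_1^2\le2\alpha_k\log\frac eq.$$

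If a real random variable $Y$ satisfies $\mathbb E[Y|B]^2\le a\log(e/\mathbb P(B))$ for all events $B$, then $\mathbb EY^2\le2ea$. Indeed, taking $B=\{\pm Y>t\}$ gives $\mathbb P(|Y|>t)\le2e^{1-t^2/a}$. Apply this on the finite space of $\mathcal A$-cells in $A$, to centered linear functionals of $\mathbb E[g|\mathcal A]$ and of $P$. We obtain
$$\operatorname{Cov}(\mathbb E[g|\mathcal A]\,|\,A)\preceq CI,\qquad\operatorname{Var}(\langle f,P\rangle|A)\le C\alpha_k\|f\|_\infty^2.$$
The real and imaginary parts of $\hat X(\chi)$ have the form $\langle f,P\rangle$ with $\|f\|_\infty\le1$. So properties 1–3 hold with $\theta_k^2=r_{k-1}^2+2C\alpha_k$.

A standard normal variable conditioned on an interval has variance at most 1 (Brascamp–Lieb). Hence $\operatorname{Cov}(g|\mathcal A)\preceq I$, and so $\Sigma_k\preceq(C+1)I$. On $(0,C+1]$ we have $(t-1)^2\lesssim t-1-\log t$. Thus (12) gives property 4. ∎

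## 6. A martingale transform estimate

**Lemma 10.** *For the filtration of Lemma 9, let $(Y_k)_{k=0}^K$ be a martingale of real $m\times d$ matrices with rows indexed by $\Omega$, and put $Y_{-1}=0$. Let $W$ be an $n\times d$ standard Gaussian matrix on the same probability space. No independence between $W$ and the filtration is assumed. Then both*
$$\mathbb E\Big\langle W,\sum_k\Delta V_k^TY_{k-1}\Big\rangle\quad\text{and}\quad\mathbb E\Big\langle W,\sum_k\Delta V_k^TY_k\Big\rangle$$
*are at most $C\sqrt\Lambda\,\|Y_K\|_{L^2}$.*

*Proof.* Put $\sigma=\|Y_K\|_{L^2}$. By (12), the two quantities differ by at most
$$\sum_k\|\mathbb E[W|\mathcal F_k]\|_{L^2}\,\theta_k\|\Delta Y_k\|_{L^2}\lesssim\Big(\sum_k2^k\theta_k^2\Big)^{1/2}\sigma\lesssim\sqrt\Lambda\,\sigma.$$
So it suffices to bound $\mathbb E\langle W,z\rangle$, where
$$z=\sum_k\Delta V_k^TY_{k-1}=\sum_kV_{X-X_k}^T\Delta Y_k.$$

*Step 1: increasing Hilbert norms.* Let $\tilde Y_k(\chi)=n^{-1/2}\sum_{t\in\Omega}\overline{\chi(t)}\,Y_k(t,\cdot)$. Plancherel's identity gives
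$$|V_v^TY_k|^2=\sum_\chi|\hat v(\chi)|^2|\tilde Y_k(\chi)|^2.$$
Define the $\mathcal F_k$-measurable objects
$$w_k(\chi)=\max_{l\le k}|\tilde Y_l(\chi)|^2-\max_{l\le k-1}|\tilde Y_l(\chi)|^2+|\Delta\tilde Y_k(\chi)|^2,$$
$$B_kv=\big(\sqrt{w_k(\chi)}\,\hat v(\chi)\big)_\chi\in\mathbb C^n=\mathbb R^{2n},\qquad\beta_k^2=\sum_\chi w_k(\chi).$$
Then
$$|V_v^TY_k|^2\le\sum_{l\le k}|B_lv|^2,\qquad|V_v^T\Delta Y_k|\le|B_kv|,\qquad|B_ke_j|=\beta_k.\tag{14}$$
Doob's inequality at each $\chi$ gives $\sum_k\mathbb E\beta_k^2\le5\sigma^2$.

Put $d_k=|B_k(X-X_k)|$ and $\rho_k=\sum_{l\ge k}d_l$. Property 3 of Lemma 9 gives $\|d_k\|_{L^2}\le\theta_k\|\beta_k\|_{L^2}$. Hence
$$\sum_k2^{k/2}\|\rho_k\|_{L^2}\lesssim\sum_l2^{l/2}\theta_l\|\beta_l\|_{L^2}\lesssim\sqrt\Lambda\,\sigma.\tag{15}$$

*Step 2: comparison with a process on a tree.* Regard the cells of $\mathcal F_k$ as the nodes at level $k$ of a tree, with nodes at different levels considered distinct. For a leaf $u\in\mathcal F_K$, let $A_k(u)$ be its ancestor at level $k$. Attach to every node $A$ new independent standard Gaussians $g_A\in\mathbb R^{2n}$ and $\gamma_A\in\mathbb R$. Set
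$$\mathcal Y(u)=\sum_k\big\langle g_{A_k(u)},B_k(X-X_k)(u)\big\rangle+\sum_k\gamma_{A_k(u)}\rho_k(u).$$
Let $u\ne v$ be leaves whose last common level is $k\ge-1$. The terms of $z(u)-z(v)$ with index at most $k$, in the second expression for $z$, sum to $V_{X(u)-X(v)}^TY_k(u)$. By (14),
$$\tfrac13|z(u)-z(v)|^2\le\sum_{l\le k}|B_l(X(u)-X(v))|^2+\rho_{k+1}(u)^2+\rho_{k+1}(v)^2\le\mathbb E(\mathcal Y(u)-\mathcal Y(v))^2.$$
For any function $\pi$ on the leaves, (C) therefore yields
$$\tfrac1{\sqrt3}\mathbb E\langle W,z\rangle\le\mathbb E\max_u\big[\tfrac1{\sqrt3}\langle W,z(u)\rangle-\pi(u)\big]+\mathbb E\pi\le\mathbb E\max_u[\mathcal Y(u)-\pi(u)]+\mathbb E\pi.\tag{16}$$
Let $P$ be the lift of $X$. For parameters $\lambda,t_k>0$, we take
$$\pi=\lambda\operatorname{Ent}P+\sum_k\Big[\frac{\beta_k^2}{2\lambda}+\frac{t_k}2d_k^2+t_k\rho_k^2+\frac2{t_k}\log\frac1{\mathbb P(A_k)}\Big].$$

*Step 3: one node.* For a concave polynomial $\phi$ of degree at most two on the simplex over $G\times\{0,\pm1\}$, let
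$$\mathsf M(\phi)=\max_p[\phi(p)-\lambda\operatorname{Ent}p].$$
For a node $A$ at level $k$, evaluate $B_k,X_k,\beta_k$ on $A$. Put $v_A(p)=B_k(\iota p-X_k)$ and
$$\psi_A(p)=\langle g_A,v_A(p)\rangle-\frac{t_k}2|v_A(p)|^2-\frac{\beta_k^2}{2\lambda}-\frac1{t_k}\log\frac1{\mathbb P(A)}.$$
We claim that, for fixed $\phi$,
$$\mathbb E\exp\big(t_k\mathsf M(\phi+\psi_A)\big)\le\mathbb P(A)\exp\big(t_k\mathsf M(\phi)\big).\tag{17}$$

The maximizer $p^*$ in $\mathsf M(\phi)$ has full support, because $t\log t$ has derivative $-\infty$ at $0$. The first-order condition and the concavity of $\phi$ give
$$\phi(p)-\lambda\operatorname{Ent}p\le\mathsf M(\phi)-\lambda\,\mathrm{KL}(p\|p^*).$$
Let $f(w)=\mathsf M(\phi+\langle w,v_A(\cdot)\rangle)$. By the Gibbs variational formula, Jensen's inequality and (14),
$$\mathbb Ef(g_A)\le\mathsf M(\phi)+\lambda\,\mathbb E\log\sum_ip_i^*e^{\langle g_A,B_k\iota e_i\rangle/\lambda}\le\mathsf M(\phi)+\frac{\beta_k^2}{2\lambda}.$$
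Also, since an infimum of maxima dominates the maximum of infima,
$$\inf_w\Big[f(w)+\frac{|g_A-w|^2}{2t_k}\Big]\ge\mathsf M\Big(\phi+\langle g_A,v_A\rangle-\frac{t_k}2|v_A|^2\Big).$$
Applying (D) to $t_kf$ proves (17).

*Step 4: the whole tree.* For a node $A$, let $\phi_A$ be the sum of $\psi_{A'}$ over $A'=A$ and all ancestors $A'$ of $A$. Put $\mathsf M_k=\max_{A\in\mathcal F_k}\mathsf M(\phi_A)$ and $\mathsf M_{-1}=\mathsf M(0)=0$.

Condition on the Gaussians at levels less than $k$, and sum (17) over $A\in\mathcal F_k$. The conditional expectation of $e^{t_k\mathsf M_k}$ is then at most $e^{t_k\mathsf M_{k-1}}$. By Jensen's inequality and induction, $\mathbb E\mathsf M_K\le0$.

Evaluate $\phi_u$ at $p=P(u)$, and use $\gamma\rho\le t\rho^2+\gamma^2/(4t)$. This gives
$$\max_u[\mathcal Y(u)-\pi(u)]\le\mathsf M_K+\sum_k\frac1{t_k}\log\sum_{A\in\mathcal F_k}\mathbb P(A)e^{\gamma_A^2/4}.$$
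Since $\mathbb Ee^{\gamma_A^2/4}=\sqrt2$, the right side has expectation at most $\sum_k1/t_k$. Using $d_k\le\rho_k$ and $H(\mathcal F_k)\lesssim2^k$ in (16), we obtain
$$\mathbb E\langle W,z\rangle\lesssim\lambda\log(3n)+\frac{\sigma^2}\lambda+\sum_k\Big(t_k\mathbb E\rho_k^2+\frac{2^k}{t_k}\Big).$$
Take the infimum over $\lambda$ and the $t_k$, and apply (15). ∎

## 7. Proof of Theorem 1

Fix a finite set $T'$ with $0\in T'\subset T$, and let $\mathcal M=\{V_x^TV_x:x\in T'\}$.

We use the following observation twice. For integrable functions $f_x$ of a Gaussian vector $g$, the quantity $\mathbb E\max_{x\in T'}f_x(g)$ is the supremum of $\mathbb Ef_X(g)$ over all $X\in T'$ measurable with respect to a box partition. To see this, let $X$ maximize $\mathbb E[f_x|\mathcal A]$, refine $\mathcal A$, and use martingale convergence.

**Step 1: the Gaussian width of $\mathcal M$.** Let $W$ be an $n\times n$ standard Gaussian matrix, and let $X$ be measurable with respect to a box partition for $W$. Apply Lemma 9 with trivial $\mathcal S_k$. We have
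$$V_X^TV_X=\sum_k\Delta V_k^TV_k+\Big(\sum_k\Delta V_k^TV_{k-1}\Big)^T.$$
Apply Lemma 10 with $Y_k=V_k$, once to $W$ and once to $W^T$. This gives
$$w:=\mathbb E\max_{M\in\mathcal M}\langle W,M\rangle\lesssim\sqrt{\mu\Lambda}.$$

**Step 2: quantizing $\mathcal M$.** Now let $g$ be standard Gaussian in $\mathbb R^G$, and let $X\in T'$ be measurable with respect to a box partition for $g$. Put $M=V_X^TV_X$. Let $D_k$ be the minimum of $\|M-\mathbb E[M|\mathcal S]\|_{L^2}$ subject to $H(\mathcal S)\le2^k$, attained at $\mathcal S_k$. We claim that
$$\sum_k2^{k/2}D_k\lesssim w.\tag{18}$$

Define
$$F(t)=\min_{\mathcal S}\big[H(\mathcal S)+t^2\|M-\mathbb E[M|\mathcal S]\|_{L^2}^2\big].$$
For every $k$ we have $F(t)\ge\min(2^k,t^2D_k^2)$. Hence $F(t)\ge\frac12\sum_k2^k1\{tD_k\ge2^{k/2}\}$, and so
$$\sum_k2^{k/2}D_k\le2\int_0^\infty F(t)\,t^{-2}\,dt.$$

Take $\mathcal M_k$ from (E). Let $b_k=\operatorname{dist}(M,\mathcal M_k)$ and $R=\operatorname{diam}\mathcal M\lesssim w$; we may assume $R>0$. For $t\le1/R$, use $F(t)\le t^2R^2$.

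For $t>1/R$, let $k^*$ be the first $k$ with $tb_k\le2^{k/2}$. Partition according to $k^*$ and a point of $\mathcal M_{k^*}$ nearest to $M$. Gibbs' inequality with the weights $2^{-k-1}2^{-2^k}$ gives
$$F(t)\lesssim\mathbb E2^{k^*}\le1+\mathbb E\sum_k2^k1\{tb_k>2^{k/2}\}.$$
The integral is therefore $O(R+\mathbb E\sum_k2^{k/2}b_k)=O(w)$. This proves (18).

**Step 3: the Gaussian chaos.** Apply Lemma 9 with these $\mathcal S_k$, and put $g_{K+1}=g$. Summation by parts gives
$$V_Xg=y+y',\qquad y=\sum_{k=0}^K\Delta V_k\,g_k,\qquad y'=\sum_{k=0}^KV_k(g_{k+1}-g_k).$$

Let $Y_k=\mathbb E[y|\mathcal F_k]$, so that $Y_K=y$. By Lemma 10,
$$\mathbb E|y|^2=\sum_k\mathbb E\langle\Delta V_kg_k,Y_k\rangle=\mathbb E\Big\langle g,\sum_k\Delta V_k^TY_k\Big\rangle\lesssim\sqrt\Lambda\,\|y\|_{L^2}.$$
Thus $\|y\|_{L^2}\lesssim\sqrt\Lambda$.

Put $M_k=V_k^TV_k$ and $\Sigma_{K+1}=0$. The summands of $y'$ are martingale differences, so
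$$\mathbb E|y'|^2=\sum_{k=0}^K\mathbb E\langle M_k,\Sigma_k-\Sigma_{k+1}\rangle=\mathbb E|V_X|^2+\sum_{k=0}^K\mathbb E\langle M_k-M_{k-1},\Sigma_k-I\rangle.\tag{19}$$
We have $\mathbb E[M|\mathcal F_k]-M_k=\sum_{l>k}\mathbb E[\Delta V_l^T\Delta V_l|\mathcal F_k]$. Therefore
$$\|M-M_k\|_{L^2}\le D_k+\sum_{l>k}\theta_l\|\Delta V_l\|_{L^2}.$$
Also $|M-M_{-1}|=|M|\le\sqrt\mu$ and $\sum_l\|\Delta V_l\|_{L^2}^2\le\mu$. By property 4 of Lemma 9, (18) and Cauchy–Schwarz, the last sum in (19) has absolute value
$$\lesssim\sqrt\mu+\sum_k2^{k/2}D_k+\sum_l2^{l/2}\theta_l\|\Delta V_l\|_{L^2}\lesssim\sqrt{\mu\Lambda}.$$
In particular $\|y'\|_{L^2}\lesssim\sqrt\mu+\sqrt\Lambda$. Expanding $|y+y'|^2$, we get
$$\big|\mathbb E\big(|V_Xg|^2-|V_X|^2\big)\big|\lesssim\sqrt{\mu\Lambda}+\Lambda.$$
Apply the opening observation to $f_x=\pm(|V_xg|^2-|V_x|^2)$. Both maxima are nonnegative because $0\in T'$. Letting $T'$ increase to a dense subset of $T$ gives
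$$\mathbb EZ(g)\lesssim\sqrt{\mu\Lambda}+\Lambda.\tag{20}$$

**Step 4: general generators and higher moments.** This reduction is standard; compare [KMR]. Let $g'$ be an independent copy of $g$, and put $Z'=\sup_{x\in T}|\langle V_xg,V_xg'\rangle|$. Polarization with $(g\pm g')/\sqrt2$ gives $\mathbb EZ'\le\mathbb EZ(g)$.

We claim that $\|Z(\xi)\|_{L^p}\lesssim\|Z'\|_{L^p}$. Split $\xi^TM\xi-\operatorname{tr}M$, where $M=V_x^TV_x$, into two parts.

* For the off-diagonal part, use (B). Then apply symmetrization and (F) to each of the two factors in turn.
* For the diagonal part $\sum_j(\xi_j^2-1)M_{jj}$, symmetrization and (F) reduce it to $\sum_jg_jg_j'M_{jj}$. This is the average over signs of $\sum_{i,j}\varepsilon_i\varepsilon_jg_ig'_jM_{ij}$, so Jensen's inequality applies.

The function $R(g)=\sup_T|V_xg|$ is 1-Lipschitz, and (20) gives $\mathbb ER\lesssim\sqrt\mu+\sqrt\Lambda$. Given $g'$, the function $Z'$ is $R(g')$-Lipschitz in $g$. The function $\mathbb E_gZ'$ is $\mathbb ER$-Lipschitz in $g'$. Gaussian concentration therefore gives
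$$\|Z'\|_{L^p}\lesssim\mathbb EZ'+\sqrt p\,\mathbb ER+p\lesssim\sqrt{\mu(\Lambda+p)}+\Lambda+p.$$
Dividing by $\mu$ and using (2) proves Theorem 1. ∎

## 8. Proofs of Corollary 2 and Theorem 4

**Proof of Corollary 2.** Put $a=\log(4s/\delta)$ and $b=\log(4\log(4s)/\delta)$. Then $1\le b\lesssim a$ and $\log a\le b$. For $A\ge e^2$ and $t_0=A\delta^{-2}ab$, it follows that $\log(2t_0)\lesssim b\log A$ and $\log(2st_0)\lesssim a\log A$.

The function $\log(2st)\log(2t)/t$ is decreasing for $t\ge e^2$. So $m/s\ge t_0$ implies
$$\frac sm\log(2m)\log\frac{2m}s\lesssim\frac{\delta^2\log^2A}A.$$
Take $A$ large, apply Theorem 1 with $p=\log(e/\eta)$, and use Markov's inequality. ∎

**Proof of Theorem 4.** Let $m_0=\lceil As\log n\rceil$, with $A=A(\delta)$ large. Split $\Omega$ at random into blocks whose sizes lie in $[m_0,2m_0]$. The matrix $\Phi^T\Phi$ is a convex combination of the corresponding matrices for the blocks. By a union bound, it suffices to treat $m_0\le m\le2m_0$ with failure probability $n^{-2}$.

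Fix $b\ne0$. The $n$ pairs $\{t,t+b\}$ split into three classes, each consisting of disjoint pairs. The probability that $\Omega$ contains $k$ pairs from a given class is at most $\binom nk(m/n)^{2k}$, which is at most $2^{-k}$ for $k\ge2em^2/n$. A union bound gives
$$\kappa\lesssim m^2/n+\log n$$
outside an event of probability $n^{-2}/2$.

If $s\ge C\log^5(2n)$, this bound implies (1), provided $C_\delta$ is a sufficiently large multiple of $A^2$. If $s<C\log^5(2n)$, then $\log^2(2m)\lesssim\log^2A+\log n$. In both cases Theorem 1 applies with $\Lambda\lesssim\log^2A+\log n$. With $p=\log(2n^2)$ we get $s(\Lambda+p)/m\lesssim(\log^2A)/A$. Markov's inequality completes the proof. ∎

## 9. Proof of Theorem 3

We use two further known facts.

* Any $m\times n$ matrix with $\delta_s\le\frac12$, where $2\le s\le n$, has $m\ge s$ and $m\gtrsim s\log(en/s)$ [FR, Cor. 10.8].
* Let $\xi$ be Rademacher or Gaussian. Let $z_1,\dots,z_N$ be $a$-separated in the Euclidean norm, with $\|z_i\|_\infty\le1$ and $|z_i|\le\sigma$. Then $\max_i\langle\xi,z_i\rangle$ has mean at least $c\min(a\sqrt{\log N},a^2)$. It deviates from its mean by more than $t$ with probability at most $Ce^{-ct^2/\sigma^2}$. See [Ta, §6.4] and [LT, Chs. 3–4].

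**Proposition 11.** *In the setting of Theorem 3, let $m$ be large and $\log^2m\le s\le m$. With probability at least $1-Cm^{-c}$,*
$$1+\delta_s\ge c\,\frac sm\log m\,\log\frac{2m}s.$$

*Proof.* Put $\ell=\lfloor m/2\rfloor$, $k=\lfloor s/8\rfloor$ and $d=\lfloor\log_4(\ell/k)\rfloor\ge1$. Then $\log(2m/s)\lesssim d\le\log m$. Choose an $\ell^{-1/2}$-separated set $\Theta\subset[\pi/4,3\pi/4]$ with $|\Theta|\ge\sqrt\ell$. For each $d$-subset $F\subset\Theta$, we define two vectors supported on $\{0,\dots,\ell-1\}$.

The first is
$$y_F(t)=(d\ell)^{-1/2}\sum_{\theta\in F}\cos(\theta t).$$
For the second, note that $\ell\ge4^dk$. By pigeonhole, there is a $k$-subset $S_F$ on which each function $j\mapsto e^{-i\theta j}$, $\theta\in F$, stays in a single quadrant. Put $x_F=k^{-1/2}1_{S_F}$ and $z_F=x_F*y_F$. This convolution does not wrap around modulo $n$.

Write $\hat v(\varphi)=\sum_tv(t)e^{-i\varphi t}$. For $|\alpha|\le\pi$ we have $|\sum_{t<\ell}e^{i\alpha t}|\le\pi/|\alpha|$. Hence $|y_F|^2=\frac12+O(d/\sqrt\ell)\le1$. It follows that
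$$\|z_F\|_\infty\le1,\qquad|z_F|\le\sqrt s,\qquad\langle\xi,z_F\rangle=\langle y_F,V_{\check x_F}\xi\rangle\le\sqrt{m(1+\delta_s)}.\tag{21}$$

Let $\theta\in F\setminus F'$ and $|\varphi-\theta|\le1/(4\ell)$. The same exponential sum bound gives
$$|\hat y_F(\varphi)|\ge\tfrac38\sqrt{\ell/d}-O(\sqrt d),\qquad|\hat y_{F'}(\varphi)|=O(\sqrt d).$$
The quadrant condition gives $|\hat x_F(\varphi)|\ge(2^{-1/2}-\frac14)\sqrt k$, and always $|\hat x_{F'}|\le\sqrt k$. So $|\hat z_F(\varphi)-\hat z_{F'}(\varphi)|\gtrsim\sqrt{s\ell/d}$. Integrating over these disjoint intervals and using Parseval's identity, we get
$$|z_F-z_{F'}|^2\gtrsim s\,|F\setminus F'|/d.$$

For a given $F$, at most $2^d|\Theta|^{d/2}$ sets $F'$ have $|F\setminus F'|\le d/2$. A greedy selection therefore gives at least
$$\binom{|\Theta|}d2^{-d}|\Theta|^{-d/2}\ge\Big(\frac{|\Theta|^{1/2}}{2d}\Big)^d\ge m^{cd}$$
vectors $z_F$ that are $c\sqrt s$-separated. Since $s\ge d\log m$, the second fact above shows that $\max_F\langle\xi,z_F\rangle\gtrsim\sqrt{sd\log m}$ with probability at least $1-Cm^{-c}$. Now apply (21). ∎

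Suppose that $\mathbb P(\delta_s\le\frac12)\ge\frac12$. Then $m\ge s$ and $m\gtrsim s\log(en/s)$. Since $\log n\le\log(en/s)+\log s$, it remains to show that $m\gtrsim s\log s\log\log s$ for large $s$.

If $s<\log^2m$, then $m>e^{\sqrt s}$ and we are done. Otherwise, Proposition 11 shows that $t=m/s\ge1$ satisfies $t\gtrsim\log s\,\log(2t)$. This first gives $t\gtrsim\log s$. Substituting back gives $t\gtrsim\log s\log\log s$. ∎
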